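\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{secdot}
\usepackage{sectsty}

\sectionfont{\centering\normalsize}
\subsectionfont{\centering\normalsize}
\subsubsectionfont{\normalsize}
\sectiondot{subsection}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{eq}{\bf The Effectivity Question}
\newtheorem*{cq}{\bf The Coray Question}
\newtheorem*{oq}{\bf Open Question}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
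\newcommand{\cU}{\mathcal{U}}
\newcommand{\KM}{K^{\mathrm M}}

\title{\large\textbf{UNBOUNDED ZERO-CYCLES ON HYPERSURFACES\\ OF DEGREE AT LEAST FOUR}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth projective variety has bounded $\CH_0$ if, over all field extensions, every zero-cycle of degree above a fixed bound is rationally equivalent to an effective one.
Voisin showed that this fails for very general complex hypersurfaces of dimension $n\geq3$ and even degree $d\geq 2\lceil (n+2)/3\rceil$.
We prove that it fails for all $n\geq2$ and all $d\geq4$, in every characteristic.
For the same $n$ and $d$, in characteristic zero, we also show that the index of a hypersurface cannot be computed from closed points of bounded degree.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$.
Following Voisin \cite[Definition 1.6]{Voi25b}, say that $X$ has \emph{bounded} $\CH_0$ if there is an integer $N$ such that, for every field extension $K/k$, every zero-cycle of degree at least $N$ on $X_K$ is rationally equivalent to an effective one.
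Curves have bounded $\CH_0$ by Riemann--Roch.
So do conic bundles over $\PP^1$ (Colliot-Th\'el\`ene--Coray \cite{CTC79}) and del Pezzo surfaces (Colliot-Th\'el\`ene \cite{CT20}, Voisin \cite{Voi25a,Voi25b}) in characteristic zero.
In the other direction, Mumford \cite{Mum68} and Roitman \cite{Roi72} proved that a nonzero holomorphic form of degree at least 2 makes $\CH_0$ unbounded.
A complex Fano variety has no such forms, and its zero-cycles of degree zero are torsion over every field.
The following question is therefore mainly about Fano hypersurfaces.

\begin{eq}
For which $n$ and $d$ does a very general hypersurface of degree $d$ in $\PP^{n+1}$ have bounded $\CH_0$?
\end{eq}

Voisin found the first unbounded Fano examples.
She proved that over $\C$ the group $\CH_0$ is unbounded when $n\geq3$, $d$ is even, and $d\geq2\lceil(n+2)/3\rceil$ \cite[Theorem 1.11]{Voi25b}.
Her proof runs Mumford's argument on the differential forms in characteristic 2 used by Koll\'ar and Totaro \cite{Tot16}, and these forms require $d$ to grow linearly with $n$.

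We settle the question for all $d\geq4$.
Call a hypersurface \emph{very general} if it is defined by a form whose coefficients are algebraically independent over the prime field.
The \emph{size} $|z|$ of a zero-cycle $z$ is the sum of the degrees of the closed points in its support.
A zero-cycle on $X_K$ is \emph{constant} if it is pulled back from $X$.
We prove (cf.\ Section \ref{sec:proof})

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of any characteristic, and let $X\subset\PP^{n+1}_k$ be a very general hypersurface of dimension $n\geq2$ and degree $d\geq4$.
For $m\geq1$, let $\delta_1,\dots,\delta_m\in X(k(X^m))$ be the points given by the projections $X^m\to X$.
If
\[
\delta_1+\dots+\delta_m=z+c\quad\text{in }\CH_0(X_{k(X^m)})
\]
with $c$ constant, then $|z|\geq m$.
\end{thm}

The bound is attained by $z=\delta_1+\dots+\delta_m$, and neither hypothesis on $n$ and $d$ can be weakened (cf.\ Theorem \ref{sharp}).
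For $o\in X(k)$, the theorem shows that the cycle $\delta_1+\dots+\delta_{N+1}-o$ of degree $N$ is not equivalent to an effective cycle.
Hence

\begin{cor}\label{unbdd}
A very general hypersurface of dimension $n\geq2$ and degree $d\geq4$ has unbounded $\CH_0$.
\end{cor}

The case $m=1$ of Theorem \ref{main} says that $X$ has no decomposition of the diagonal, and this case is known.
The specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP16} gave it in a linear range (Totaro \cite{Tot16}) and then in a logarithmic range (Schreieder \cite{Sch19}).
It was recently obtained in all dimensions by Hotchkiss for $d\geq5$ \cite{Hot26} and by B\"ohning--von Bothmer--Pirutka--Zhang for quartics \cite{BBPZ26}; see Liang--Xu \cite{LX26} for characteristic 2.
Those statements do not imply unboundedness: del Pezzo surfaces over non-closed fields can have bounded $\CH_0$ and no decomposition of the diagonal.

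Our proof replaces Mumford's differential form by an element of an exterior power of a value group modulo 2.
We degenerate $X$ to an affine quadric bundle $Y$ over a torus with coordinates $x_1,\dots,x_r$.
Over a henselian field, the assignment $P\mapsto v(x_1(P))\wedge\dots\wedge v(x_r(P))$ extends to a homomorphism on $\CH_0(Y)$.
Each closed point contributes one decomposable tensor, whereas $m$ independent points give a tensor of rank $m$.
The rank comparison is Mumford's idea.
Pairing zero-cycles with symbols goes back to Rost and Merkurjev \cite{Ros96,Mer08}, and the use of the symbol $\{x_1,\dots,x_r\}$ on a quadric bundle with monomial coefficients is due to Schreieder \cite{Sch19}.
Degenerations serving the case $m=1$ appear in the papers above; for affine degenerations see also \cite{LZ25}, and for tropical ones \cite{NO22}.
The construction below is self-contained and does not use the case $m=1$.

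There is a companion question about closed points.
The \emph{index} of a variety is the greatest common divisor of the degrees of its closed points.
Coray showed that a smooth cubic surface of index 1 has a point of degree 1, 4 or 10 \cite{Cor76}.
Voisin removed 10 \cite{Voi25a}, and Alexeev--Schreieder removed 4 \cite{AS26}.
Following a suggestion in \cite{CT20}, Voisin asked for bounds of this kind on Fano hypersurfaces \cite[Questions 1.2 and 1.3]{Voi25b}.

\begin{cq}
Fix $n$ and $d$.
Is there an integer $N$ such that every smooth hypersurface of dimension $n$, degree $d$ and index 1, over a field of characteristic zero, has closed points of degree at most $N$ whose degrees have greatest common divisor 1?
\end{cq}

She answered it negatively for quartic threefolds and fourfolds \cite[Theorem 1.4]{Voi25b}.
A short argument, independent of Theorem \ref{main}, gives a negative answer in the whole range (cf.\ Section \ref{sec:points}).

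\begin{thm}\label{coray}
Let $n\geq2$ and $d\geq4$.
Let $X\subset\PP^{n+1}_F$ be the generic hypersurface of degree $d$, where $F$ is generated over $\C$ by its indeterminate coefficients.
For every $m\geq1$ there is a field $L\supseteq F$ such that $X_L$ has a closed point of degree $m$, and every closed point of $X_L$ of degree less than $m$ has degree divisible by $d$.
\end{thm}

If $m$ is prime to $d$, then $X_L$ has index 1, while the degrees of its closed points of degree less than $m$ are all multiples of $d$.

\section{Preliminaries on Zero-Cycles and Symbols}\label{sec:prelim}

We use the group $\CH_0$ of \cite{Ful98} for schemes of finite type over a field, proper or not.
The size of a zero-cycle does not increase under extension of the ground field or under restriction to an open subscheme.

Let $A$ be a discrete valuation ring with fraction field $K$ and residue field $\kappa$, and let $\mathcal V$ be a quasiprojective $A$-scheme.
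There is a \emph{specialization} homomorphism
\[
\CH_0(\mathcal V_K)\to\CH_0(\mathcal V_\kappa)
\]
which sends a closed point $P$ to the cycle of the special fiber of its closure \cite[\S20.3]{Ful98}.
The closure of $P$ in a projective compactification of $\mathcal V$ is finite and flat of degree $[K(P):K]$ over $A$.
So specialization of cycles does not increase size.
A rational point specializes to its reduction if it extends to a point of $\mathcal V(A)$, and to zero otherwise.

Valuations are written additively and may have any rank.
The value group of a valued field $(E,v)$ is denoted $\Gamma_E$.
It does not change on passing to the henselization.
If $K$ is henselian and $E/K$ is finite, then $v$ extends uniquely to $E$, and $[\Gamma_E:\Gamma_K]$ divides $[E:K]$ by Ostrowski's theorem \cite[Chapter 17]{Efr06}.
For a torsion-free abelian group $\Gamma$, the group $\bigwedge^r\Gamma$ embeds in $\bigwedge^r(\Gamma\otimes\Q)$, and its quotient by 2 is $\bigwedge^r(\Gamma/2\Gamma)$.
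An element of the form $\gamma_1\wedge\dots\wedge\gamma_r$ is called \emph{decomposable}; this includes zero.

Let $\KM_r$ denote Milnor $K$-theory.
We use the following standard facts, valid over arbitrary fields \cite[Section 1 and Proposition 2.2]{Ros96}.
\begin{enumerate}[(K1)]
\item For a finite extension $E/K$ there is a norm $N_{E/K}:\KM_r(E)\to\KM_r(K)$.
Norms are transitive, and restriction followed by norm is multiplication by $[E:K]$.
The image of $N_{E/K}\xi$ in $\KM_r(\overline K)$ is $[E:K]_{\mathrm{insep}}\sum_\sigma\sigma\xi$, where $\sigma$ runs over the $K$-embeddings of $E$ in $\overline K$.
\item Let $\widetilde C$ be a regular projective integral curve over $K$, and let $\xi\in\KM_{r+1}(K(\widetilde C))$.
Then $\sum_Q N_{K(Q)/K}\,\partial_Q\xi=0$, where $Q$ runs over the closed points and $\partial_Q$ is the residue map.
\end{enumerate}
The residue map is determined by $\partial_Q\{\pi,u_1,\dots,u_r\}=\{\bar u_1,\dots,\bar u_r\}$ and $\partial_Q\{u_0,\dots,u_r\}=0$, for a uniformizer $\pi$ and units $u_i$.

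Let $(E,v)$ be a valued field and $a\in E\setminus\{0,1\}$.
Either one of $v(a)$ and $v(1-a)$ is zero, or the two are equal.
So there is a homomorphism
\[
\lambda_E:\KM_r(E)\to\textstyle\bigwedge^r\Gamma_E,\qquad\{a_1,\dots,a_r\}\mapsto v(a_1)\wedge\dots\wedge v(a_r).
\]
Call $a_1,\dots,a_r\in E^\times$ \emph{independent} if their values are linearly independent in $\Gamma_E/2\Gamma_E$.
This holds exactly when $\lambda_E\{a_1,\dots,a_r\}\notin2\bigwedge^r\Gamma_E$.
It implies that the values are linearly independent over $\Z$.

\section{Lemmata}

The first two lemmas describe how $\lambda$ behaves under norms and residues.

\begin{lem}\label{norm}
Let $K$ be a henselian valued field, $E/K$ a finite extension, and $\xi\in\KM_r(E)$.
\begin{enumerate}[{\normalfont(a)}]
\item If $\xi$ is a symbol, then $\lambda_K(N_{E/K}\xi)$ is decomposable in $\bigwedge^r\Gamma_K$.
\item If $\lambda_E(\xi)\in2\bigwedge^r\Gamma_E$, then $\lambda_K(N_{E/K}\xi)\in2\bigwedge^r\Gamma_K$.
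\end{enumerate}
\end{lem}

\begin{proof}
Every $K$-embedding of $E$ in $\overline K$ preserves the valuation.
So (K1) gives
\[
\lambda_K(N_{E/K}\xi)=[E:K]\,\lambda_E(\xi)\quad\text{in }\textstyle\bigwedge^r(\Gamma_K\otimes\Q).
\]
Both claims follow if $[E:K]\,\gamma_1\wedge\dots\wedge\gamma_r$ is a decomposable element of $\bigwedge^r\Gamma_K$ for all $\gamma_i\in\Gamma_E$.
We may assume that the $\gamma_i$ span a lattice $H$ of rank $r$.
The index $e=[H:H\cap\Gamma_K]$ divides $[\Gamma_E:\Gamma_K]$, hence divides $[E:K]$.
A basis $\beta_1,\dots,\beta_r$ of $H\cap\Gamma_K$ satisfies $\beta_1\wedge\dots\wedge\beta_r=\pm e\,\gamma_1\wedge\dots\wedge\gamma_r$, which proves the claim.
\end{proof}

Let $E$ be a field with a discrete valuation $\ord$, a uniformizer $\pi$ and a residue field $\kappa$, and let $v$ be a valuation on $\kappa$.
The \emph{composite valuation} on $E$ sends $\pi^au$, for a unit $u$, to $(a,v(\bar u))$ in the lexicographically ordered group $\Gamma_E=\Z\times\Gamma_\kappa$.

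\begin{lem}\label{residue}
Suppose that $x_1,\dots,x_r\in E^\times$ are not independent for the composite valuation.
Then $\lambda_\kappa(\partial\{g,x_1,\dots,x_r\})\in2\bigwedge^r\Gamma_\kappa$ for every $g\in E^\times$.
\end{lem}

\begin{proof}
Put $\varepsilon=(1,0)\in\Gamma_E$.
Define $\iota:\bigwedge^{r+1}\Gamma_E\to\bigwedge^r\Gamma_\kappa$ by $\iota(\varepsilon\wedge\beta)=\beta$ for $\beta\in\bigwedge^r\Gamma_\kappa$ and by $\iota=0$ on $\bigwedge^{r+1}\Gamma_\kappa$.
Then $\lambda_\kappa\circ\partial=\iota\circ\lambda_E$, because the two sides agree on the generators $\{\pi,u_1,\dots,u_r\}$ and $\{u_0,\dots,u_r\}$.
By hypothesis $\lambda_E\{x_1,\dots,x_r\}$ is divisible by 2, and therefore so is $\lambda_E\{g,x_1,\dots,x_r\}$.
\end{proof}

\begin{lem}\label{rank}
Let $r\geq2$, and let $e_{il}$, for $1\leq i\leq r$ and $1\leq l\leq m$, be linearly independent vectors in a vector space $V$.
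Then $\omega=\sum_{l=1}^m e_{1l}\wedge\dots\wedge e_{rl}$ is not a sum of fewer than $m$ decomposable elements of $\bigwedge^rV$.
\end{lem}

\begin{proof}
Otherwise $\omega\in\bigwedge^rW$ for a subspace $W$ of dimension less than $rm$.
Every contraction of $\omega$ with $r-1$ linear forms then lies in $W$.
Choose linear forms $e_{il}^*$ dual to the $e_{il}$, and fix $i$ and $l$.
Since $r\geq2$, contraction with the forms $e_{jl}^*$, $j\neq i$, kills all summands but the $l$-th and gives $\pm e_{il}$.
So $W$ contains all $rm$ vectors, a contradiction.
\end{proof}

\section{Technical Results}

In this section $(k_1,v)$ is an algebraically closed valued field with prime field $k_0$, and $t\in k_1^\times$ satisfies $v(t)>0$.
The group $v(k_1^\times)$ is divisible, so it lies in $2\Gamma_E$ for every valued extension $E$ of $k_1$.
We first construct an invariant of zero-cycles, then a variety that carries it, and finally a degeneration to that variety.

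\begin{defn}\label{confined}
Let $Y$ be an affine $k_1$-scheme of finite type with units $x_1,\dots,x_r\in\cO(Y)^\times$.
We call $Y$ \emph{confined} if the following holds for every valued extension $E$ of $k_1$ and every $P\in Y(E)$ such that $x_1(P),\dots,x_r(P)$ are independent: for each $f\in\cO(Y)$ there is $a\in k_1^\times$ with $v(f(P))\geq v(a)$.
\end{defn}

It is enough to check this condition on generators of the $k_1$-algebra $\cO(Y)$.

\begin{prop}\label{invariant}
Let $Y$ be confined, and let $K$ be a henselian valued extension of $k_1$.
There is a homomorphism
\[
\rho:\CH_0(Y_K)\to\textstyle\bigwedge^r(\Gamma_K/2\Gamma_K)
\]
that sends every closed point to a decomposable element and sends $P\in Y(K)$ to the class of $v(x_1(P))\wedge\dots\wedge v(x_r(P))$.
\end{prop}

\begin{proof}
For a closed point $P$ of $Y_K$, put
\[
\rho(P)=\lambda_K\big(N_{K(P)/K}\{x_1(P),\dots,x_r(P)\}\big)\bmod2 .
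\]
This is decomposable by Lemma \ref{norm}.(a).
It remains to show that $\rho(\operatorname{div}g)=0$ for every integral closed curve $C\subset Y_K$ and every $g\in K(C)^\times$.
Let $\widetilde C$ be the regular projective model of $C$, and put $\xi=\{g,x_1,\dots,x_r\}\in\KM_{r+1}(K(C))$.
By (K2),
\begin{equation}\label{recip}
\sum_{Q\in\widetilde C}\lambda_K\big(N_{K(Q)/K}\,\partial_Q\xi\big)=0 .
\end{equation}

Suppose that $Q$ lies over a point $P\in C$.
The $x_i$ are units at $Q$, so $\partial_Q\xi=\ord_Q(g)\{x_1(P),\dots,x_r(P)\}$.
By (K1), the term of $Q$ in \eqref{recip} reduces modulo 2 to $\ord_Q(g)\,[K(Q):K(P)]\,\rho(P)$.
These terms add up to $\rho(\operatorname{div}g)$.

Suppose that $Q$ does not lie over $C$.
As $C$ is closed in the affine scheme $Y_K$, some $f\in\cO(Y)$ has a pole at $Q$.
Give $K(C)$ the composite $w$ of $\ord_Q$ and the valuation of $K(Q)$.
Then $w(f)<w(a)$ for all $a\in k_1^\times$.
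Apply Definition \ref{confined} to the generic point of $C$, viewed in $Y(K(C))$.
It shows that $x_1,\dots,x_r$ are not independent for $w$.
By Lemma \ref{residue} and Lemma \ref{norm}.(b), the term of $Q$ in \eqref{recip} is divisible by 2.
So \eqref{recip} reduces modulo 2 to $\rho(\operatorname{div}g)=0$.
\end{proof}

We identify the group of Laurent monomials in $x_1,\dots,x_r$ with $\Z^r\subset\mathbb R^r$.
The \emph{class} of a monomial is its image in $(\Z/2\Z)^r$.
For a set $M$ of monomials, $M^a$ denotes the set of products of $a$ elements of $M$, with repetitions allowed.

\begin{defn}\label{datum}
Let $r\geq2$ and $s\geq1$.
A \emph{quartic datum} of dimension $n=r+s-1$ consists of pairs $(\mu_1,c_1),\dots,(\mu_s,c_s)$ and a finite set $D$ of Laurent monomials.
Each $c_j$ is a Laurent monomial, each $\mu_j$ is a Laurent monomial or 0, and $\mu_s=0$.
With
\[
M_j=\{1,x_1,\dots,x_r\}\cup\{\mu_i:i<j,\ \mu_i\neq0\},
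\]
we require the following.
\begin{enumerate}[(D1)]
\item $c_j\in M_j^2$ for all $j$. If $\mu_j\neq0$, then also $c_j\mu_j\in M_j^3$ and $c_j\mu_j^2\in M_j^4$.
\item $D\subset M_s^4$, and $c_s$ lies in the interior of the convex hull of $D$ in $\mathbb R^r$.
\item The classes of $c_1,\dots,c_s$ are distinct, and none is the class of an element of $D$.
\end{enumerate}
\end{defn}

To a quartic datum we attach the polynomial
\[
q=\sum_{j<s}c_jy_j^2+c_s(y_s^2+y_s)+t\sum_{\nu\in D}\nu
\]
and the $n$-dimensional affine scheme
\[
Y=\Spec k_1[x_1^{\pm1},\dots,x_r^{\pm1},y_1,\dots,y_s]/(q).
\]

\begin{prop}\label{model}
Let $Y$ be attached to a quartic datum.
\begin{enumerate}[{\normalfont(a)}]
\item $Y$ is confined.
\item For every $m\geq1$ there are a henselian valued extension $K$ of $k_1$ and points $P_1,\dots,P_m\in Y(K)$ with the following properties.
The $rm$ elements $x_i(P_l)$ are independent, the derivative $\partial q/\partial y_s$ is nonzero at each $P_l$, and $(P_1,\dots,P_m)$ lies over a generic point of $Y^m$.
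\end{enumerate}
\end{prop}

\begin{proof}
(a) Take a point over $E$ at which $x_1,\dots,x_r$ are independent.
Distinct monomials then have distinct values, and monomials of distinct classes have distinct values modulo $2\Gamma_E$.
Dividing $q=0$ by $c_s$, we find that the terms
\begin{equation}\label{terms}
(c_j/c_s)\,y_j^2\quad(j<s),\qquad y_s^2+y_s,\qquad t\,\nu/c_s\quad(\nu\in D)
\end{equation}
have sum zero.
If $y_s^2+y_s$ has negative value, that value is $2v(y_s)$.
So by (D3), the terms of negative value in \eqref{terms} have pairwise distinct values.
In a vanishing sum the least value occurs at least twice.
Hence every term in \eqref{terms} has value $\geq0$.

In particular $v(\nu/c_s)\geq-v(t)$ for all $\nu\in D$.
By (D2), each of the monomials $x_i$ and $x_i^{-1}$ has a positive power that is a product of monomials $\nu/c_s$.
So $v(x_i^{\pm1})\geq-Nv(t)$ for some integer $N\geq0$.
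The remaining terms give $v(y_s)\geq0$ and $2v(y_j)\geq v(c_s/c_j)$.
Thus every generator of $\cO(Y)$ has value at least that of a power of $t$.

(b) Take indeterminates $x_{il}$ and $\eta_{jl}$ for $1\leq i\leq r$, $1\leq j<s$ and $1\leq l\leq m$.
Give $k_1(\eta)$ the Gauss valuation.
Extend it to $k_1(\eta,x)$ by
\[
v\Big(\sum_Ia_Ix^I\Big)=\min_{a_I\neq0}\,(v(a_I),I)\in\Gamma_{k_1}\times\Z^{rm},
\]
with the lexicographic order.
The $x_{il}$ are then independent.
Let $K$ be the henselization.

For each $l$, substitute $x_i=x_{il}$ and $y_j=t\eta_{jl}$ for $j<s$.
The equation $q=0$ becomes $y_s^2+y_s+b_l=0$, where the first coordinate of $v(b_l)$ is at least $v(t)>0$.
By Hensel's lemma it has a root in $K$ of positive value.
This defines $P_l\in Y(K)$, and $\partial q/\partial y_s=c_s(2y_s+1)$ is nonzero there.
The coordinates of $P_1,\dots,P_m$ generate a field of transcendence degree $m(r+s-1)=\dim Y^m$ over $k_1$, which gives the last assertion.
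\end{proof}

Conditions (D1) and (D2) allow us to obtain $Y$ as a limit of quartics.
Let $\tau$ be an indeterminate, and let $x_1,\dots,x_r,u_1,\dots,u_s$ be coordinates on $\mathbb A^{n+1}$.
Where $\tau x_1\cdots x_r\neq0$, introduce new coordinates $y_j$ by
\begin{equation}\label{subst}
u_j=\mu_j+\tau^{a_j}y_j,\qquad a_j=3^{s-j}.
\end{equation}

\begin{prop}\label{degen}
For every quartic datum there is a polynomial $\Psi\in k_0[t,\tau^{-1}][x,u]$ of degree at most 4 in $(x,u)$ with the following property.
For every $\Phi\in k_1[x,u]$, the substitution \eqref{subst} transforms $\Psi+\tau\Phi$ into an element of $k_1[\tau][x^{\pm1},y]$ that is congruent to $q$ modulo $\tau$.
\end{prop}

\begin{proof}
An element of $M_j^a$ can be lifted to a monomial of degree at most $a$ in $x$ and $u_1,\dots,u_{j-1}$, by writing $u_i$ in place of each factor $\mu_i$.
Using (D1), choose lifts $C_j$, $C_j'$, $C_j''$ of $c_j$, $c_j\mu_j$, $c_j\mu_j^2$ of degrees at most 2, 3, 4.
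If $\mu_j=0$, take $C_j'=C_j''=0$.
The polynomial
\[
B_j=C_ju_j^2-2C_j'u_j+C_j''
\]
has degree at most 4, and
\[
B_j\equiv c_j(u_j-\mu_j)^2\pmod{u_1-\mu_1,\dots,u_{j-1}-\mu_{j-1}}
\]
in $k_0[x^{\pm1},u]$.
Since $a_i>2a_j$ for $i<j$, the substitution \eqref{subst} gives $\tau^{-2a_j}B_j\equiv c_jy_j^2$ modulo $\tau$.

Using (D2), let $G$ be a sum of lifts of degree at most 4 of the elements of $D$.
Put
\[
\Psi=\sum_{j=1}^s\tau^{-2a_j}B_j+\tau^{-1}C_su_s+tG .
\]
We have $u_s=\tau y_s$, so $\tau^{-1}C_su_s\equiv c_sy_s$ modulo $\tau$.
Finally $G\equiv\sum_{\nu\in D}\nu$ and $\tau\Phi\equiv0$ modulo $\tau$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We first prove the theorem for every $n$ that is the dimension of a quartic datum.
We then exhibit a datum for each $n\geq2$.

\subsection{The Specialization Argument}

Fix a quartic datum of dimension $n$, and suppose that
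\begin{equation}\label{relation}
\delta_1+\dots+\delta_m=z+c
\end{equation}
in $\CH_0(X_{k(X^m)})$, with $c$ constant and $|z|<m$.

\medskip\noindent
\textit{Step 1: change of ground field.}
Let $\Phi$ be the polynomial of degree $d$ in $(x,u)$ with indeterminate coefficients $\varphi_I$.
Let $k_1$ be an algebraic closure of $k(\varphi)(t)$, with an extension of the $t$-adic valuation, and let $k_2$ be an algebraic closure of $k_1(\tau)$.
Put $f=\Psi+\tau\Phi$, with $\Psi$ as in Proposition \ref{degen}.
Since $d\geq4$, this polynomial has degree $d$.
Its coefficients have the form $\psi_I+\tau\varphi_I$ with $\psi_I\in k_0(t,\tau)$, so they are algebraically independent over $k$.

Complete the coefficients of $X$ to a transcendence basis of $k/k_0$.
Send them to the corresponding coefficients of $f$, and fix the other elements of the basis.
This extends to a field embedding $k\to k_2$, under which $X$ becomes the projective closure $X'$ of $\{f=0\}$.
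So a relation \eqref{relation} with $|z|<m$ holds over $k_2(X'^m)$.
It involves finitely many points, curves and functions.
Hence it holds over $k'(X'^m)$ for a finite extension $k'$ of $k_1(\tau)$, with $|z|<m$ and with $c$ a combination of $k'$-rational points.

\medskip\noindent
\textit{Step 2: specialization.}
Let $R\subset k'$ be a discrete valuation ring dominating $k_1[\tau]_{(\tau)}$.
Its residue field is $k_1$.
Write $f$ in the coordinates $(x,y)$ of \eqref{subst}, and put
\[
\cU=\Spec R[x^{\pm1},y]/(f).
\]
The generic fiber of $\cU$ is a dense open subset of $X'_{k'}$.
The special fiber is $Y$, by Proposition \ref{degen}.

Choose $K$ and $P_1,\dots,P_m$ as in Proposition \ref{model}.(b), and let $\zeta$ be the generic point of $Y^m$ below $(P_1,\dots,P_m)$.
Since $\partial q/\partial y_s$ is nonzero at each $P_l$, the $m$-fold fiber product $\cU^m$ is smooth over $R$ at $\zeta$.
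Its local ring $A$ at $\zeta$ is therefore a discrete valuation ring, with fraction field $k'(X'^m)$ and residue field $\kappa(\zeta)\subset K$.
The projections $\cU^m\to\cU$ extend the points $\delta_l$ to points of $\cU(A)$, and these reduce to the $P_l$.

Restrict \eqref{relation} to the generic fiber of $\cU_A$, specialize, and extend scalars from $\kappa(\zeta)$ to $K$.
By Section \ref{sec:prelim} we obtain
\begin{equation}\label{special}
P_1+\dots+P_m=z'+c'\quad\text{in }\CH_0(Y_K),\qquad|z'|<m.
\end{equation}
A $k'$-point of $\cU$ specializes to a $k_1$-point or to zero.
So $c'$ is a combination of points of $Y(k_1)$.

\medskip\noindent
\textit{Step 3: comparison of ranks.}
By Proposition \ref{model}.(a), we may apply the homomorphism $\rho$ of Proposition \ref{invariant} to \eqref{special}.
We have $\rho(c')=0$, because $v(k_1^\times)\subset2\Gamma_K$.
The support of $z'$ has fewer than $m$ points, so $\rho(z')$ is a sum of fewer than $m$ decomposable elements.
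On the other hand,
\[
\rho(P_1+\dots+P_m)=\sum_{l=1}^mv(x_1(P_l))\wedge\dots\wedge v(x_r(P_l)),
\]
and the $rm$ vectors on the right are linearly independent in $\Gamma_K/2\Gamma_K$.
This contradicts Lemma \ref{rank}.

\subsection{The Quartic Data}

In each case the pairs $(\mu_j,c_j)$ are listed in order.
We write $e_i$ for the class of $x_i$.

\subsubsection{$2\leq n\leq4$ and $r=2$}

Take $n-2$ of the pairs $(0,x_1)$ and $(0,x_2)$, followed by $(0,x_1x_2)$.
Put $D=\{1,x_1^4,x_2^4\}$.

\begin{proof}[Verification]
Here $s=n-1$, and (D1) is clear.
The point $(1,1)$ is interior to the triangle with vertices $(0,0)$, $(4,0)$, $(0,4)$, which gives (D2).
The elements of $D$ have class 0, and the $c_j$ have distinct nonzero classes.
\end{proof}

\subsubsection{$5\leq n\leq9$ and $r=3$}

Begin with $(x_1x_2,1)$ and $(x_2x_3,x_1)$.
Continue with $n-5$ of the pairs
\[
(0,x_3),\qquad(0,x_1x_2),\qquad(0,x_2x_3),\qquad(0,x_1x_2x_3),
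\]
and end with $(0,x_1x_2^2x_3)$.
Put
\[
D=\{x_2,\ x_2^3,\ x_1^4x_2,\ x_1^4x_2^3,\ x_2x_3^4,\ x_2^3x_3^4\}.
\]

\begin{proof}[Verification]
Here $s=n-2$.
Condition (D1) is clear for the first pair.
For the second it follows from $c_2\mu_2=x_1x_2x_3$ and $c_2\mu_2^2=\mu_1x_2x_3^2$.
For the others it follows from $x_1x_2x_3=\mu_1x_3$ and $c_s=\mu_1\mu_2$.

We have $x_1^4x_2=\mu_1x_1^3$ and $x_1^4x_2^3=\mu_1^3x_1$, and likewise with $x_3$ and $\mu_2$.
So $D\subset M_s^4$.
The convex hull of $D$ is the prism
\[
\{(i_1,i_2,i_3):\ i_1\geq0,\ i_3\geq0,\ i_1+i_3\leq4,\ 1\leq i_2\leq3\},
\]
whose interior contains $c_s=(1,2,1)$.
The elements of $D$ have class $e_2$.
The seven possible monomials $c_j$ represent the seven other classes.
\end{proof}

\subsubsection{$n\geq10$ and $r\geq4$}

Write $n=3r-2+\epsilon$ with $r\geq4$ and $\epsilon\in\{0,1,2\}$.
Put $w_i=x_{i-1}x_i$ for $2\leq i\leq r$.
Take the pairs in the following table, from top to bottom and with $i$ increasing in each row.
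Of the two starred rows, use $\epsilon$.
\[
\begin{array}{l|c|c|c|c|c}
 & \mu_j & c_j & c_j\mu_j & c_j\mu_j^2 & \text{class of }c_j\\ \hline
 & w_2 & 1 & x_1x_2 & x_1^2x_2^2 & 0\\
3\leq i\leq r & w_i & x_{i-2} & x_{i-2}x_{i-1}x_i & w_{i-1}x_{i-1}x_i^2 & e_{i-2}\\
2\leq i\leq r-1 & x_i^{-1} & w_iw_{i+1} & x_{i-1}x_ix_{i+1} & x_{i-1}x_{i+1} & e_{i-1}+e_{i+1}\\
 & x_r^{-1} & w_rx_r & x_{r-1}x_r & x_{r-1} & e_{r-1}\\
\ast & 0 & x_1x_2 & & & e_1+e_2\\
\ast & 0 & x_2x_3 & & & e_2+e_3\\
 & 0 & x_1x_r & & & e_1+e_r
\end{array}
\]
Put
\[
D=\{x_rx_1^2\}\cup\{x_rx_i^2,\ x_rx_i^{-2}:2\leq i\leq r\}.
\]

\begin{proof}[Verification]
There are $s=2r-1+\epsilon$ pairs, so $r+s-1=n$.
The table writes $c_j$, $c_j\mu_j$ and $c_j\mu_j^2$ as products of at most 2, 3 and 4 elements of $M_j$, which is (D1).

The set $M_s$ contains $x_i^{-1}$ for $2\leq i\leq r$, so $D\subset M_s^4$.
After division by $x_r$, the convex hull of $D$ is the pyramid
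\[
\{(i_1,\dots,i_r):\ i_1\geq0,\ i_1+|i_2|+\dots+|i_r|\leq2\}.
\]
Its interior contains $c_s/x_r=(1,0,\dots,0)$, which gives (D2).

The classes in the last column are distinct, because $r-1\geq3$.
None equals $e_r$, which is the class of every element of $D$.
This is (D3).
\end{proof}

\noindent Every $n\geq2$ occurs in one of the three cases, and Theorem \ref{main} is proved.

\section{Closed Points of Small Degree}\label{sec:points}

We now prove Theorem \ref{coray}.
Fix $d\geq4$ and $m\geq1$.
Say that a form of degree $d$ over a field $L$ has \emph{property $(\ast)$} if $d$ divides $[E:L]$ whenever the form has a nontrivial zero over an extension $E/L$ of degree less than $m$.
Equivalently, every closed point of degree less than $m$ on the associated hypersurface has degree divisible by $d$.

We begin with surfaces.
Let $S$ be a smooth projective surface and $B$ a smooth variety over a field of characteristic zero.
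A class $Z\in\CH^2(B\times S)$ induces a map
\[
Z^*:H^0(S,\Omega_S^2)\to H^0(B,\Omega_B^2).
\]
This map depends only on the restriction of $Z$ to the generic fiber over $B$, and it commutes with pull-back along morphisms of smooth varieties $B'\to B$.
If the generic fiber of $Z$ is effective of degree $e$, then $Z^*\omega$ becomes a sum of $e$ pull-backs of $\omega$ on a generically finite cover of $B$.
So $Z^*\omega$ has rank at most $2e$.
For these facts see \cite{Mum68} and \cite[Section 2]{Voi25b}.
The next lemma adapts Voisin's device of restricting a correspondence to a copy of the variety inside its symmetric power \cite[\S1.2.4]{Voi25b}.

\begin{lem}\label{surface}
Let $S\subset\PP^3_{F_0}$ be the generic surface of degree $d\geq4$, where $F_0$ is generated over $\C$ by its coefficients.
Let $L_2\subset F_0(S^m)$ be the fixed field of the symmetric group $\mathfrak S_m$.
Then $S_{L_2}$ has a closed point of degree $m$, and its equation has property $(\ast)$.
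\end{lem}

\begin{proof}
The $m$ projections $S^m\to S$ form one Galois orbit over $L_2$, hence define a closed point of degree $m$.

Let $Q$ be a closed point of $S_{L_2}$ of degree $e<m$.
It spreads out to an effective $\mathfrak S_m$-invariant cycle $Z$ on $S^m\times S$ of degree $e$ over $S^m$.
Since $d\geq4$, there is a nonzero $\omega\in H^0(S,\Omega_S^2)$.
As $H^0(S,\Omega_S^1)=0$, the invariant form $Z^*\omega$ equals $\sum_{l}\pr_l^*\omega'$ for some $\omega'\in H^0(S,\Omega_S^2)$.
If $\omega'\neq0$, this form has generic rank $2m>2e$.
So $Z^*\omega=0$.
Pulling back along the diagonal $S\to S^m$ gives a class $Z'\in\CH^2(S\times S)$ of degree $e$ over the first factor, with $Z'^*\omega=0$.

Let $\delta\in S(F_0(S))$ be the generic point, and let $h$ be the class of a line section.
We claim that $\delta$ and $h$ generate $\CH_0(S_{F_0(S)})$.
Consider the variety $I$ of triples $(g,p,p')$, where $g$ is a form of degree $d$ vanishing at two distinct points $p,p'\in\PP^3$.
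It is a vector bundle over an open subset of $\PP^3\times\PP^3$, so its Chow ring is generated by the two hyperplane classes.
The generic fiber of $(g,p,p')\mapsto(g,p)$ is $S_{F_0(S)}\setminus\{\delta\}$.
Restriction to this fiber is surjective on Chow groups and kills the first hyperplane class.
The claim follows.

Write the generic fiber of $Z'$ as $a\delta+bh$.
The constant class $h$ acts as zero on forms, so $0=Z'^*\omega=a\omega$.
Thus $a=0$ and $e=bd$.
\end{proof}

To raise the dimension we use Springer's argument over complete discretely valued fields \cite{Spr55}.

\begin{lem}\label{springer}
Let $g$ be a form of degree $d$ over $L$ with property $(\ast)$.
Then the following forms over $L((t))$ have property $(\ast)$:
\begin{enumerate}[{\normalfont(a)}]
\item $g+ty^d$, where $y$ is a new variable;
\item $g+tg'$, where $g'$ is any form of degree $d$ over $L$ in the same variables as $g$.
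\end{enumerate}
\end{lem}

\begin{proof}
Let $E/L((t))$ be an extension of degree less than $m$ over which the form has a nontrivial zero.
Then $[E:L((t))]=e\,[\overline E:L]$, where $e$ is the ramification index and $\overline E$ is the residue field.
In both cases the vector $x$ of old coordinates is nonzero.
Scale it to be integral with nonzero reduction $\bar x$.
If $g(\bar x)=0$, then $d$ divides $[\overline E:L]$.
Otherwise we are in case (a) and $g(x)$ is a unit.
Then $g(x)+ty^d=0$ gives $e+d\ord_E(y)=0$, so $d$ divides $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coray}]
Let $g_2$ be the equation of the surface in Lemma \ref{surface}, and put
\[
g=g_2+t_3y_3^d+\dots+t_ny_n^d\qquad\text{over}\qquad L_n=L_2((t_3))\cdots((t_n)).
\]
This is a form in $n+2$ variables, and it has property $(\ast)$ by Lemma \ref{springer}.(a).
The point of degree $m$ on the surface gives a closed point of degree $m$ in the smooth locus of $\{g=0\}$.

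Now list the monomials $T_1,\dots,T_N$ of degree $d$ in these variables, and put
\[
\widetilde g=g+\theta_1T_1+\dots+\theta_NT_N\qquad\text{over}\qquad L=L_n((\theta_1))\cdots((\theta_N)).
\]
By Lemma \ref{springer}.(b), $\widetilde g$ has property $(\ast)$.
At each of the $N$ steps, Hensel's lemma lifts the smooth point of degree $m$ to a smooth point over the unramified extension of degree $m$ with the same residue field.
The lift again has degree exactly $m$, since its reduction does.
Finally, the coefficients of $\widetilde g$ are algebraically independent over $\C$.
They define an embedding $F\to L$ for which $X_L=\{\widetilde g=0\}$.
\end{proof}

\section{Conclusions and an Open Question}

The range of Theorem \ref{main} is exact.

\begin{thm}\label{sharp}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of dimension $n\geq1$ and degree $d\geq1$ over an algebraically closed field.
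The following are equivalent.
\begin{enumerate}[{\normalfont I.}]
\item $n\geq2$ and $d\geq4$.
\item For every $m$, the least size of a zero-cycle rationally equivalent to $\delta_1+\dots+\delta_m$ modulo constant cycles is $m$.
\item This least size is unbounded as $m$ varies.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{main} shows that I implies II, and II implies III.
Suppose that I fails, and fix $o\in X(k)$.
If $n=1$, the least size is at most the genus, by Riemann--Roch.
If $d\leq2$, then $X$ is rational and every zero-cycle is equivalent to a multiple of $o$.

Let $d=3$, and let $h$ be the class of a line section.
Given $P,Q\in X(K)$, choose a line $\ell$ through both, tangent to $X$ if $P=Q$.
Intersecting with $\ell$ gives $P+Q+P'=h$ in $\CH_0(X_K)$ for some $P'\in X(K)$; if $\ell\subset X_K$, take $P'=P$.
In the same way $P'+o+P''=h$ for some $P''\in X(K)$.
So $P+Q=P''+o$, and by induction the least size is at most 1.
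\end{proof}

Hyperplanes and smooth quadrics over an algebraically closed field have bounded $\CH_0$.
By Corollary \ref{unbdd}, the Effectivity Question therefore remains open only for cubics of dimension at least 3.
We do not settle that case, nor the Coray Question for cubics \cite[Question 1.2]{Voi25b}.

\begin{oq}
Does a very general complex cubic hypersurface of dimension at least 3 have bounded $\CH_0$?
\end{oq}

The proof of Theorem \ref{sharp} shows that sums of rational points cannot give a negative answer, so the method of Section \ref{sec:proof} does not apply.
The same chord construction handles closed points whose residue fields are towers of quadratic extensions.
It says nothing about a closed point of large odd degree, and that is where the difficulty lies.

\end{document}
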